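\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\T{\mathbb T}
\def\e{\mathbf e}\def\eps{\varepsilon}\def\bphi{\boldsymbol\varphi}
\def\fs{\mathfrak s}\def\cB{\mathcal B}\def\cE{\mathcal E}
\def\cQ{\mathcal Q}\def\cX{\mathcal X}\def\cZ{\mathcal Z}
\def\le{\leqslant}\def\ge{\geqslant}

\begin{document}

\title[Large values of weighted Weyl sums]{Large Values of Weighted Weyl Sums and Restriction Estimates Without Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weak discrete restriction conjecture of Henriot (2017) for all polynomial curves, and for paraboloids of every degree and dimension. We also show that, for an arbitrary system of integer polynomials, a scale-invariant restriction estimate with a factor $N^\eps$ implies the estimate without this factor at every larger exponent. For eigenfunctions of the Laplacian on $\T^d$, $d\ge5$, we obtain the optimal $L^\rho$-bound, with no loss, for $\rho>2(d-1)/(d-3)$. This improves the range $\rho>2d/(d-4)$ of Pezzi (2026).
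\end{abstract}

\maketitle

\section{Introduction}

\subsection{Set-up and motivation}
Let $\bphi=(\varphi_1,\ldots,\varphi_r)$ be a family of nonconstant polynomials in $\Z[X_1,\ldots,X_n]$, and put
$$
k_j=\deg\varphi_j,\qquad k=\max_j k_j,\qquad K=k_1+\ldots+k_r.
$$
We always assume that the leading forms of $\varphi_1,\ldots,\varphi_r$ are linearly independent. For $n=1$ this means that the degrees are distinct. Any family which is linearly independent modulo constants can be brought to this shape by a nonsingular integer matrix, which changes none of the integrals below.

We study the \emph{weighted Weyl sums}
$$
S(\alpha)=\sum_{x\in\{1,\ldots,N\}^n}a_x\,\e(\alpha\cdot\bphi(x)),\qquad \sum_x|a_x|^2=1,
$$
where $\e(z)=\exp(2\pi iz)$ and $\alpha\in\T^r=(\R/\Z)^r$. The \emph{discrete restriction problem} asks for which $\rho$ one has
\begin{equation}\label{eq:sharp}
\int_{\T^r}|S(\alpha)|^\rho d\alpha\ll N^{n\rho/2-K}
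\end{equation}
uniformly in the weights. Decoupling, efficient congruencing and divisor bounds typically lead instead to
\begin{equation}\label{eq:loss}
\int_{\T^r}|S(\alpha)|^\rho d\alpha\ll N^{n\rho/2-K+\eps}\qquad\text{for every }\eps>0.
\end{equation}
The factor $N^\eps$ is not acceptable in density increment arguments, or for dispersive equations at critical regularity. The usual way to remove it is a \emph{truncated estimate}
\begin{equation}\label{eq:trunc}
\int_{|S(\alpha)|\ge N^{n/2-\theta}}|S(\alpha)|^\rho d\alpha\ll N^{n\rho/2-K}.
\end{equation}
Following Henriot~\cite{Hen}, we say that $\bphi$ satisfies the \emph{weak discrete restriction conjecture} if there is $\theta>0$ such that~\eqref{eq:trunc} holds for all $\rho>2K/n$. This has been expected for all curves, that is, for $n=1$. Constant weights on a small subcube show that~\eqref{eq:trunc} fails for $\rho<2K/n$.

The same questions arise for the eigenfunctions
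\begin{equation}\label{eq:eig}
\psi(\alpha)=\sum_{x\in\Z^d,\ x\cdot x=N^2}a_x\,\e(\alpha\cdot x),\qquad\sum_x|a_x|^2=1,
\end{equation}
of the Laplacian on $\T^d$, where $N^2$ is a positive integer. For $d\ge5$ and $\rho>2d/(d-2)$, a conjecture going back to Bourgain~\cite{Bo3} predicts that
\begin{equation}\label{eq:sphere}
\|\psi\|_\rho\ll N^{(d-2)/2-d/\rho},
\end{equation}
see~\cite[Conjecture~1.1]{Pez}. Constant weights show that neither~\eqref{eq:sharp} nor~\eqref{eq:sphere} can be improved.

\subsection{Notation}
We write $U\ll V$ or $U=O(V)$ if $|U|/V$ is bounded in terms of $\bphi$ (or $d$), $\rho$ and $\eps$. Here $\eps>0$ is arbitrarily small and may change from line to line. The constants $\delta$, $C$, $c$ and $\theta$ depend \emph{only} on $\bphi$ (or $d$).

The letter $p$ denotes a prime, $\omega(q)$ is the number of prime divisors of $q$, and $1/\rho+1/\rho'=1$. We use $|\cdot|$ for the maximum norm of a vector and $\lambda$ for the Lebesgue measure. The least common denominator of $\xi\in\Q^r$ is $q(\xi)$.

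\subsection{Previous results}
Bourgain~\cite{Bo1,Bo2} has proved~\eqref{eq:trunc} in the full range for the squares and for the quadratic paraboloid; see~\cite{HH2,KV} for other quadratic surfaces.

For the moment curve $(X,\ldots,X^k)$, the bound~\eqref{eq:loss} holds for $\rho\ge k(k+1)=2K$ by the work of Bourgain, Demeter and Guth~\cite{BDG} and Wooley~\cite[Corollary~1.4]{Wo2}. Earlier, Wooley~\cite{Wo1} obtained~\eqref{eq:sharp} for $\rho>4K$, and Henriot~\cite{Hen} has obtained~\eqref{eq:trunc} for $\rho>2K+4$.

Henriot and Hughes~\cite{HH1} have reached the full range for the curves $(X^k)$ and $(X,X^k)$. They point out that for other monomial curves their method lacks efficient majorants on the major arcs. For the paraboloid
\begin{equation}\label{eq:parab}
\bphi=(X_1,\ldots,X_n,\,X_1^k+\ldots+X_n^k)
\end{equation}
with $k\ge3$ they reach the full range when
$$
n<\frac{k^2-2k}{1-k\tau},\qquad\tau=\max\left\{2^{1-k},\frac1{k(k-1)}\right\},
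$$
and the range $\rho>(2K+2k)/n$ in general.

Bourgain and Demeter~\cite[Theorem~2.7]{BD} have proved~\eqref{eq:sphere}, with an extra factor $N^\eps$, for $\rho\ge2(d-1)/(d-3)$. Pezzi~\cite{Pez} has recently removed this factor for $d\ge5$ and $\rho>2d/(d-4)$. He has also reduced it to a power of $\log N$ for $d\ge6$, $\rho>2d/(d-3)$, and for $d=5$, $\rho>6$.

\subsection{New bounds}
Our first result settles the weak discrete restriction conjecture for curves and paraboloids.

\begin{theorem}\label{thm:weak}
Suppose that $n=1$, or that $\bphi$ is given by~\eqref{eq:parab} with $n\ge1$ and $k\ge2$. Then there is $\theta>0$, depending only on $\bphi$, such that~\eqref{eq:trunc} holds for every $\rho>2K/n$.
\end{theorem}

Henriot~\cite[Theorem~1.4]{Hen} solves translation-invariant diagonal systems of degrees $1,\ldots,k$ in sets of density $(\log N)^{-\gamma}$, for a small $\gamma>0$, using $s>k(k+1)+4$ variables. As he remarks after that theorem, the bound~\eqref{eq:trunc} for $\rho>2K$ is the only missing input for $s>k(k+1)$. Theorem~\ref{thm:weak} supplies it.

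For a general family the correct range of $\rho$ is not known. Nevertheless, the factor $N^\eps$ can always be removed.

\begin{theorem}\label{thm:removal}
Let $n$ and $\bphi$ be arbitrary. If~\eqref{eq:loss} holds for some $\rho=\rho_1\ge2$, then~\eqref{eq:sharp} holds for every $\rho>\rho_1$.
\end{theorem}

Together with~\cite{BDG,Wo2}, this gives the following.

\begin{cor}
For $\bphi=(X,\ldots,X^k)$ the bound~\eqref{eq:sharp} holds for every $\rho>k(k+1)$.
\end{cor}

For spheres we have analogues of both theorems.

\begin{theorem}\label{thm:sphere}
Let $d\ge5$. There is $\theta>0$ such that for every $\rho>2d/(d-2)$ the functions~\eqref{eq:eig} satisfy
$$
\int_{|\psi(\alpha)|\ge N^{(d-2)/2-\theta}}|\psi(\alpha)|^\rho d\alpha\ll N^{(d-2)\rho/2-d}.
$$
If~\eqref{eq:sphere} holds up to a factor $N^\eps$ at some exponent $\rho_1\ge2d/(d-2)$, then it holds as stated for all $\rho>\rho_1$. In particular, \eqref{eq:sphere} holds for
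$$
\rho>\frac{2(d-1)}{d-3}.
$$
\end{theorem}

For example, for $d=5$ we obtain $\rho>4$ in place of $\rho>10$. Our range also contains all the cases in which~\cite{Pez} has a logarithmic loss.

The proofs of Theorems~\ref{thm:weak} and~\ref{thm:sphere} use the discrete Stein--Tomas argument and the truncated divisor function of Bourgain~\cite{Bo1,Bo2}. As in the level set bounds of Baker, Chen and Shparlinski~\cite[Lemmas~2.5 and~2.9]{BCS}, we sort the major arcs by the size of the complete sum at each prime, rather than by the size of the denominator. The main new point is Lemma~\ref{lem:local}, which does this while controlling the Fourier transform of every piece. For restriction modulo $q$ see~\cite{HW}, and for a Stein--Tomas argument for real curves see~\cite{CDH}.

Theorem~\ref{thm:removal} is a discrete counterpart of the $\eps$-removal lemma of Tao~\cite{Tao}. We replace his sparse families of balls by a ball-growing procedure, familiar from graph theory~\cite{Awe}, applied to an arithmetic height. Each ball is then compared with a much shorter Weyl sum.

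\section{Bounds of weighted Weyl sums}

\subsection{Approximations of Weyl sums}
We treat two cases together. In the \emph{polynomial case} we put $\cX=\{1,\ldots,N\}^n$. In the \emph{spherical case} we take $d\ge5$ and put
$$
\cX=\{x\in\Z^d:~x\cdot x=N^2\},\qquad\bphi(x)=x,\qquad r=K=d,\qquad k_j=1.
$$
In both cases let
$$
F(\alpha)=\frac1{\sqrt{\#\cX}}\sum_{x\in\cX}a_x\e(\alpha\cdot\bphi(x)),\qquad
\kappa(\alpha)=\frac1{\#\cX}\sum_{x\in\cX}\e(\alpha\cdot\bphi(x)),
$$
so that $|F|\le1$ and $|\kappa|\le1$. Our results are trivial for bounded $N$, so we may take $N$ large.

Let $D=D_N$ be the diagonal matrix with entries $N^{k_1},\ldots,N^{k_r}$. The \emph{height} of $\alpha\in\T^r$ is
$$
h(\alpha)=\min_{\xi\in\Q^r}q(\xi)\bigl(1+|D(\alpha-\xi)|\bigr).
$$
Clearly
\begin{equation}\label{eq:height}
h(-\alpha)=h(\alpha),\qquad h(\alpha+\alpha')\le h(\alpha)h(\alpha').
\end{equation}

We now define a probability measure $\nu$ on $\R^r$ and a function $\fs$ on $(\Q/\Z)^r$. In the polynomial case, $\nu$ is the image of the Lebesgue measure on $[0,1]^n$ under the leading forms of $\bphi$, and $\fs(\xi)$ is the mean value of the periodic function $\e(\xi\cdot\bphi(x))$ over $x\in\Z^n$.

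In the spherical case, $\nu$ is the normalised measure on the unit sphere. For $\xi\in q^{-1}\Z^d$ we put
$$
U_q(\xi)=q^{-d}\sum_{\substack{t\bmod q\\ \gcd(t,q)=1}}\ \sum_{x\in(\Z/q\Z)^d}\e\bigl(t(x\cdot x-N^2)/q+\xi\cdot x\bigr),
$$
and we put $U_q(\xi)=0$ for other $\xi$. The bound for Gauss sums gives $U_q(\xi)\ll q^{1-d/2}$. It is classical that for $d\ge5$ both $N^{2-d}\#\cX$ and the singular series $\sum_qU_q(0)$ lie between two positive constants. We set
$$
\fs(\xi)=\sum_{q\ge1}U_q(\xi)\Big/\sum_{q\ge1}U_q(0).
$$
In both cases we write $I(\beta)=\int\e(\beta\cdot y)\,d\nu(y)$.

\begin{lemma}\label{lem:approx}
There is $\delta>0$ with the following properties.
\begin{itemize}
\item[(i)] We have $\kappa(\alpha)\ll h(\alpha)^{-\delta}+N^{-\delta}$.
\item[(ii)] If $q(\xi)(1+|\beta|)\le N^\delta$, then
$$
\kappa(\xi+D^{-1}\beta)=\fs(\xi)I(\beta)+O(N^{-\delta}).
$$
In the polynomial case the error is $O(q(\xi)(1+|\beta|)/N)$ for all $\xi$ and $\beta$.
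\end{itemize}
\end{lemma}

\begin{proof}
\emph{Polynomial case.} For (ii) we split the sum into residue classes modulo $q(\xi)$ and compare each part with an integral. The terms of lower degree change the phase $D^{-1}\beta\cdot\bphi(x)$ by $O(|\beta|/N)$.

For (i) we use Weyl's inequality in the following form, which is the case of $\R/\Z$, with equal sides, of~\cite[Theorem~8.6]{GT}. Suppose that $P=\sum_{\mathbf i}u_{\mathbf i}X^{\mathbf i}$ has degree at most $k$ and $|\sum_{x\in\cX}\e(P(x))|\ge\eta N^n$, where $0<\eta\le1/2$. Then either $N\le\eta^{-O(1)}$, or there is a positive integer $q\le\eta^{-O(1)}$ such that each $qu_{\mathbf i}$ with $\mathbf i\ne0$ is within $\eta^{-O(1)}N^{-i_1-\ldots-i_n}$ of an integer.

Take $P=\alpha\cdot\bphi$. Since the leading forms are independent, a fixed nonzero integer multiple of $\alpha_j$ is a fixed integer combination of the $u_{\mathbf i}$ of degree $k_j$ and the $\alpha_l$ with $k_l>k_j$. In the second alternative, descending induction on $k_j$ gives $h(\alpha)\le\eta^{-O(1)}$. This proves (i).

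\emph{Spherical case.} By Magyar, Stein and Wainger~\cite[Proposition~4.1]{MSW}, uniformly in $\alpha$,
$$
\frac{\#\cX}{N^{d-2}}\,\kappa(\alpha)=c_d\sum_{q\ge1}\sum_{\xi'\in q^{-1}\Z^d}U_q(\xi')\Psi(q(\alpha-\xi'))I(N(\alpha-\xi'))+O(N^{2-d/2}).
$$
Here $c_d>0$, and $\Psi$ is a fixed smooth function supported in $(-1/2,1/2)^d$ and equal to $1$ near $0$. For each $q$ at most one $\xi'$ contributes, so the terms with $q>Y$ give $O(Y^{-1/2})$. We also have $I(\beta)\ll(1+|\beta|)^{-2}$.

Take $Y=h(\alpha)^{1/2}$. For $q\le Y$ we have $1+N|\alpha-\xi'|\ge Y$, and (i) follows.

For (ii) take $\delta=1/8$, $Y=N^{1/4}$ and $\alpha=\xi+\beta/N$. If $q\le Y$ and $\xi'\ne\xi$, then $|\alpha-\xi'|\gg N^{-3/8}$, so these terms give $O(N^{-1})$. If $q\le Y$ and $\xi'=\xi$, then the value of $\Psi$ is $1$. Hence the right hand side is $c_dI(\beta)\sum_qU_q(\xi)+O(N^{-1/8})$. It remains to divide by the same formula at $\alpha=0$.
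\end{proof}

\subsection{Bounds of oscillatory integrals}
Until the end of Section~\ref{sec:freq} we work in one of the following three cases, with exponents $A$ and $B$ as shown.
$$
\begin{array}{ll|c|c|c}
 & &A&B&\rho_0=2+2B/A\\ \hline
\text{(C)}&\text{curves with }K\ge3&1/2&(K-1)/2&2K\\
\text{(P)}&\text{paraboloids~\eqref{eq:parab}}&n/k&1&2K/n\\
\text{(S)}&\text{spheres}&(d-2)/2&1&2d/(d-2)
\end{array}
$$
Note that $B\ge1$ in each case.

\begin{lemma}\label{lem:real}
For $\rho>\rho_0$ and $u\in L^1(\R^r)\cap L^{\rho'}(\R^r)$ we have
$$
\int\left|\int_{\R^r}u(\beta)\e(\beta\cdot y)\,d\beta\right|^2d\nu(y)\ll\|u\|_{\rho'}^2.
$$
\end{lemma}

\begin{proof}
By the Stein--Tomas theorem in the form of Greenleaf~\cite{Gr}, this holds for $\rho\ge2+2/A$ for any smooth compactly supported measure on a hypersurface whose Fourier transform is $O(|\beta|^{-A})$. This covers (S). In case (P) we majorise $\nu$ using a smooth product cutoff. The Fourier transform then decays rapidly unless $|\beta_r|\gg|\beta|$, and otherwise it is $O(|\beta|^{-n/k})$ by van der Corput's lemma in each variable.

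In case (C) the measure $\nu$ lives on a monomial curve, whose first $r$ derivatives are independent for parameters in $[1/2,1]$. On this arc the bound holds for $\rho>r(r+1)$ by Drury's theorem~\cite{Dr} (for $r=1$, by the Hausdorff--Young inequality). Note that $r(r+1)\le2K$. By scaling, the arc with parameters in $[2^{-i-1},2^{-i}]$ contributes $O(2^{-i(1-2K/\rho)}\|u\|_{\rho'}^2)$, and we sum over $i\ge0$.
\end{proof}

\subsection{Decomposition of complete rational sums}
Let $\Gamma_p$ be the $p$-primary part of $(\Q/\Z)^r$, which we identify with the dual group of $\Z_p^r$. We write $\xi_p$ for the component of $\xi$ in $\Gamma_p$. By the Chinese remainder theorem, $\fs(\xi)=\prod_p\fs(\xi_p)$.

\begin{lemma}\label{lem:local}
There are a constant $C\ge1$ and a nonzero polynomial $G\in\Z[Z_1,\ldots,Z_r]$, with degree and content $O(1)$ and coefficients $O(N^2)$, for which the following holds. For each prime $p$ there are functions $T_{p^j}$ on $\Gamma_p$, $j\ge1$, supported on $\{\xi:~1<q(\xi)\le p^{Cj}\}$, such that
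$$
\fs(\xi)=\sum_{j\ge1}T_{p^j}(\xi)\quad(\xi\in\Gamma_p\setminus\{0\}),\qquad|T_{p^j}(\xi)|\le Cp^{-Aj}.
$$
Moreover, for $z\in\Z^r$ the sums $m_{p^j}(z)=\sum_{\xi}T_{p^j}(\xi)\e(-\xi\cdot z)$ satisfy
$$
|m_{p^j}(z)|\le\begin{cases}Cp^{Bj}&\text{if }p\mid G(z),\\ C&\text{if }p\nmid G(z).\end{cases}
$$
\end{lemma}

\begin{proof}
{\bf Case (P).} Let $G=Z_1^k+\ldots+Z_n^k-Z_r$. Put $T_{p^j}(\xi)=\fs(\xi)$ if the last coordinate of $\xi$ has denominator $p^j$, and $T_{p^j}(\xi)=0$ otherwise. For such $\xi$ (also when $j=0$), shifting $x$ by multiples of $p^j$ shows that $\fs(\xi)=0$ unless $p^j\xi=0$. Hua's bound $O(q^{1-1/k})$ for complete sums of degree $k$, see~\cite{St}, gives $T_{p^j}\ll p^{-jn/k}$. By orthogonality, $m_{p^j}(z)$ is the Ramanujan sum $c_{p^j}(G(z))$. Its modulus is at most $p^j$, and is at most $1$ if $p\nmid G(z)$.

{\bf Case (S).} Let $G=Z\cdot Z-N^2$ and $\sigma_p=\sum_{j\ge0}U_{p^j}(0)$. The product of all the $\sigma_p$ is $\gg1$, while every subproduct is $O(1)$. Hence $|\sigma_p|\gg1$. We put $T_{p^j}(\xi)=\sigma_p^{-1}U_{p^j}(\xi)$ for $\xi\ne0$. Then
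$$
m_{p^j}(z)=\sigma_p^{-1}\bigl(c_{p^j}(G(z))-U_{p^j}(0)\bigr),
$$
and all the claims follow.

{\bf Case (C).} We write $f^{[s]}=f^{(s)}/s!$ and extend $|\cdot|_p$ to $\overline{\Q}_p$. Suppose that $f\in\Q_p[X]$ is nonconstant and that $R>0$ is the distance from $x\in\Z_p$ to the nearest root of $f$. Factorising $f(x+Y)/f(x)$, we see that
\begin{equation}\label{eq:root}
|f^{[s]}(x)|_p\le R^{-s}|f(x)|_p,\qquad s\ge1.
\end{equation}
We also note that the $x\in\Z_p$ within distance $R$ of a given point of $\overline{\Q}_p$ form a set of measure at most $R$. Those at distance less than $p^{-\ell}$ form a set of measure at most $p^{-\ell-1}$.

\emph{Construction.} For $x\in\Z_p$, $\ell\ge0$ and $i\in\{0,1\}$, let $\Lambda_{2\ell+i}(x)$ be the $\Z_p$-module spanned by the vectors
$$
p^{i+\ell s}\bphi^{[s]}(x),\qquad s=1,\ldots,k.
$$
By Taylor's formula it depends only on $x$ modulo $p^\ell$. We have $\Lambda_{j+1}(x)\subseteq\Lambda_j(x)$ and $\Lambda_{2\ell+i}(x)\subseteq p^{\ell+i}\Z_p^r$. If the degrees are ordered increasingly, then the vectors $\bphi^{[k_1]}(x),\ldots,\bphi^{[k_r]}(x)$ form a triangular matrix. Its determinant is the product $\Delta$ of the leading coefficients of $\bphi$. Therefore
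\begin{equation}\label{eq:vol}
\operatorname{vol}\Lambda_{2\ell+i}(x)\gg p^{-\ell K-ir},\qquad\Lambda_{2\ell+i}(x)\supseteq\Delta p^{\ell k+i}\Z_p^r.
\end{equation}

Define
$$
M_j(z)=\int_{\Z_p}\frac{\mathbf 1[z-\bphi(x)\in\Lambda_j(x)]}{\operatorname{vol}\Lambda_j(x)}\,dx,\qquad z\in\Z_p^r.
$$
This function is locally constant, and its Fourier transform is
$$
V_j(\xi)=\int_{\Z_p^r}M_j(z)\e(\xi\cdot z)\,dz=\int_{\Z_p}\e(\xi\cdot\bphi(x))\,\mathbf 1[\xi\perp\Lambda_j(x)]\,dx.
$$
Thus $V_j(0)=1$, and $V_j(\xi)=\fs(\xi)$ when $j$ is large in terms of $\xi$. We put
$$
T_p=V_1-\mathbf 1_{\{0\}},\qquad T_{p^j}=V_j-V_{j-1}\quad(j\ge2).
$$
Then $m_p=M_1-1$ and $m_{p^j}=M_j-M_{j-1}$ for $j\ge2$. The claim about supports follows from~\eqref{eq:vol}.

\emph{The size of $T_{p^j}$.} If $p\nmid\Delta$ then $V_0=\mathbf 1_{\{0\}}$, and if $p\mid\Delta$ then the bound on $T_p$ is trivial. So it suffices to show that
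\begin{equation}\label{eq:diff}
|V_j(\xi)-V_{j-1}(\xi)|\le k^3p^{-j/2},\qquad j\ge1.
\end{equation}
Lift $\xi$ to $\Q_p^r$, and put $P=\xi\cdot\bphi$ and $b_s=p^{\ell s}P^{[s]}(x)$. The condition $\xi\perp\Lambda_{2\ell+i}(x)$ means that $\max_{s\ge1}|b_s|_p\le p^i$.

Suppose that $b_s\ne0$ and $|b_s|_p\ge|b_1|_p$ for some $s\ge2$. Let $R$ be the distance from $x$ to the nearest root of $P'$. Either $R=0$, or~\eqref{eq:root} with $f=P'$ gives
\begin{equation}\label{eq:crit}
|sb_s|_p\le(p^{-\ell}/R)^{s-1}|b_1|_p.
\end{equation}
Since $|s|_p\ge1/k$, we obtain $R\le kp^{-\ell}$. Hence such $x$ form a set of measure at most $k^2p^{-\ell}$.

If $j=2\ell+1$, then $V_j-V_{j-1}$ is the integral of $\e(P)$ over those classes modulo $p^\ell$ on which $\max_s|b_s|_p=p$. The mean value of $\e(P)$ on the class of $x$ is
$$
\e(P(x))\,p^{-1}\sum_{y\bmod p}\e(b_1y+\ldots+b_ky^k).
$$
It vanishes unless $|b_s|_p=p$ for some $s\ge2$, which confines $x$ to the set above. Its modulus is at most $kp^{-1/2}$, by the Weil bound if $p>k$ and trivially if $p\le k$. This gives~\eqref{eq:diff}.

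If $j=2\ell+2$, then every $x$ which contributes satisfies $|b_1|_p\le p<|b_s|_p$ for some $s\ge2$. For $p\le k$ these $x$ have measure at most $k^2p^{-\ell}\le k^3p^{-\ell-1}$. For $p>k$ we have $|s|_p=1$, so~\eqref{eq:crit} gives $R<p^{-\ell}$, and the measure is at most $kp^{-\ell-1}$. This again gives~\eqref{eq:diff}.

\emph{The size of $m_{p^j}$.} Let $j=2\ell+i$ and $f=\varphi_1-z_1$. If $z-\bphi(x)\in\Lambda_j(x)$, then
$$
|f(x)|_p\le p^{-i}\max_{s\ge1}p^{-\ell s}|f^{[s]}(x)|_p.
$$
By~\eqref{eq:root}, the distance from $x$ to some root of $f$ is at most $p^{-\ell}$, and is strictly smaller if $i=1$. These $x$ have measure at most $kp^{-\ell-i}$. As $K\ge r(r+1)/2\ge2r-1$, we derive from~\eqref{eq:vol} that
$$
M_j(z)\ll p^{\ell(K-1)+i(r-1)}\le p^{j(K-1)/2}.
$$

Finally, we choose $G$. For $j\ge1$, only $x$ with $\bphi(x)\equiv z\pmod p$ contribute to $M_j(z)$. If $r\ge2$, we fix a nonzero $G$ with $G(\bphi(X))=0$. Then $M_j(z)=0$ when $p\nmid G(z)$. If $r=1$, we let $G(Z)$ be the resultant of $\varphi_1(X)-Z$ and $\varphi_1'(X)$. When $p\nmid G(z)$, every contributing $x$ has $|\varphi_1'(x)|_p=1$, so $\Lambda_j(x)=p^{\ell+i}\Z_p$. Hensel's lemma then gives $M_j(z)\le k$.
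\end{proof}

We extend these definitions multiplicatively. For $q=\prod_pp^{j_p}$ we put $T_q(\xi)=\prod_pT_{p^{j_p}}(\xi_p)$, where a factor with $j_p=0$ means $\mathbf 1_{\{0\}}(\xi_p)$, and
$$
m_q(z)=\sum_{\xi\in(\Q/\Z)^r}T_q(\xi)\e(-\xi\cdot z)=\prod_{p\mid q}m_{p^{j_p}}(z).
$$
If $T_q(\xi)\ne0$, then $q(\xi)\le q^C$, and $q$ has the same prime divisors as $q(\xi)$. Uniformly in $e$, there are $O(Q^\eps)$ integers $q\le Q$ with radical $e$. Also $C^{\omega(q)}\ll q^\eps$. Therefore
\begin{equation}\label{eq:TQ}
\sum_{Q/2<q\le Q}|T_q(\xi)|\ll Q^{-A+\eps},\qquad\sum_{q\le H}T_q(\xi)=\fs(\xi)+O(H^{-A/2}).
\end{equation}

\subsection{Structure of large Weyl sums}
We fix a real function $\chi\in C^\infty(\R^r)$ supported in $[-1,1]^r$ with $\int\chi^2=1$. For $H\ge2$ we put
\begin{align*}
W(z)&=H^rN^{-K}\int\chi\bigl(H(D^{-1}z-y)\bigr)^2d\nu(y),\\
\kappa_H(\alpha)&=\sum_{z\in\Z^r}W(z)\sum_{q\le H}m_q(z)\,\e(\alpha\cdot z).
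\end{align*}
Let $L=r+A+B+3$ and
$$
c=\min\left\{\frac A2,\ \frac\delta{C+3},\ \frac1{2C+4},\ \frac1L\right\}.
$$

\begin{lemma}\label{lem:model}
For $2\le H\le N^c$ we have $\kappa(\alpha)=\kappa_H(\alpha)+O(H^{-c})$.
\end{lemma}

\begin{proof}
Let $w(\beta)=\int\chi(v)^2\e(\beta\cdot v)\,dv$. This is a Schwartz function with $w(0)=1$. By Poisson summation,
$$
\kappa_H(\alpha)=\sum_{\substack{\xi\in\Q^r\\ q(\xi)\le H^C}}\ \sum_{q\le H}T_q(\xi)\,I(D(\alpha-\xi))\,w(D(\alpha-\xi)/H).
$$
The points $D\xi$ in this sum are at least $NH^{-2C}\ge H^4$ apart. So the terms with $|D(\alpha-\xi)|>H^2$ contribute $O(H^{-1})$, and at most one $\xi$ remains.

If none remains, then $h(\alpha)\ge H$ and we use Lemma~\ref{lem:approx}(i). Otherwise $\alpha=\xi+D^{-1}\beta$ with $q(\xi)(1+|\beta|)\le H^{C+3}\le N^\delta$. By Lemma~\ref{lem:approx}(ii) and~\eqref{eq:TQ},
$$
\kappa_H(\alpha)=\kappa(\alpha)w(\beta/H)+O(H^{-c}).
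$$
If $|\beta|\le H^{1/2}$, then $w(\beta/H)=1+O(H^{-1/2})$. If $|\beta|>H^{1/2}$, then $h(\alpha)\ge H^{1/2}$, and $\kappa(\alpha)\ll H^{-c}$ by Lemma~\ref{lem:approx}(i).
\end{proof}

Let $\cB$ be the set of $z\in\Z^r$ with $|D^{-1}z|\le2+\max\{|y|:~y\in\operatorname{supp}\nu\}$. It contains every $z\in\Z^r$ with $W(z)\ne0$. Lemma~\ref{lem:local} gives the trivial bound
\begin{equation}\label{eq:triv}
\sum_{q\le H}|m_q(z)|\ll H^{B+2}.
\end{equation}
We now show that, for most $z$, summation over $q$ costs almost nothing.

\begin{lemma}\label{lem:except}
Let $2\le H\le N^c$ and $\eps>0$. There is a set $\cZ\subseteq\cB$ with $\#\cZ\ll N^KH^{-L}$ such that
$$
\sum_{q\le Q}|m_q(z)|\ll Q^BH^{3\eps},\qquad z\in\cB\setminus\cZ,\quad1\le Q\le H.
$$
\end{lemma}

\begin{proof}
Let $t(z)$ be the number of squarefree $e\le H$ dividing $G(z)$. Write $q=q_1q_2$, where all primes dividing $q_1$, and none dividing $q_2$, divide $G(z)$. Then $|m_q(z)|\le C^{\omega(q)}q_1^B$. There are $O(H^\eps t(z))$ choices for $q_1$, and at most $Q/q_1$ choices for $q_2$. Since $B\ge1$,
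$$
\sum_{q\le Q}|m_q(z)|\ll Q^BH^{2\eps}t(z).
$$

Fix an integer $s\ge(L+1)/\eps$. If $H^s>N$, let $\cZ$ be the set of zeros of $G$ in $\cB$. It has $O(N^{K-1})=O(N^KH^{-L})$ elements. Outside it, the divisor bound gives $t(z)\ll N^{\eps/s}\le H^\eps$.

If $H^s\le N$, let $\cZ=\{z\in\cB:~t(z)>H^\eps\}$. The polynomial $G$ has at most $C_0p^{r-1}$ zeros modulo $p$, where $C_0=O(1)$. So a squarefree $e\le N$ divides $G(z)$ for $O(N^KC_0^{\omega(e)}/e)$ points $z\in\cB$. We expand $t(z)^s$ and group the terms by the least common multiple $e\le H^s$ of the $s$ divisors. This gives
$$
\sum_{z\in\cB}t(z)^s\ll N^K\prod_{p\le H}(1+2^sC_0/p)\ll N^KH.
$$
Hence $\#\cZ\ll N^KH^{1-s\eps}\le N^KH^{-L}$.
\end{proof}

\subsection{Frequency of large weighted sums}\label{sec:freq}
For a bounded measurable function $g$ on $\T^r$ we put
$$
\cQ(g)=\int_{\T^r}\int_{\T^r}\kappa(\alpha-\alpha')g(\alpha')\overline{g(\alpha)}\,d\alpha\,d\alpha'
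=\frac1{\#\cX}\sum_{x\in\cX}|\widehat g(\bphi(x))|^2.
$$
For $0<\eta\le1$ let $\cE(\eta)=\{\alpha\in\T^r:~|F(\alpha)|\ge\eta\}$. For a measurable set $\cE\subseteq\cE(\eta)$ let $g_\cE=\mathbf 1_\cE F/|F|$. Applying Cauchy's inequality to the sum over $x$ in $\int F\overline{g_\cE}$, we obtain
\begin{equation}\label{eq:TT}
\eta^2\lambda(\cE)^2\le\cQ(g_\cE).
\end{equation}
These definitions and~\eqref{eq:TT} apply to every $\bphi$.

\begin{lemma}\label{lem:form}
In cases {\rm(C)}, {\rm(P)} and {\rm(S)}, for $\rho>\rho_0$ and $2\le H\le N^c$ we have
$$
\cQ(g)\ll H^\eps N^{-2K/\rho}\|g\|_{\rho'}^2+H^{-c}\|g\|_1^2.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:model},
$$
\cQ(g)=\sum_{z\in\cB}W(z)\sum_{q\le H}m_q(z)|\widehat g(z)|^2+O(H^{-c}\|g\|_1^2).
$$
Let $\cZ$ be as in Lemma~\ref{lem:except}. Since $W\ll H^rN^{-K}$, we see from~\eqref{eq:triv} that the points of $\cZ$ contribute $O(H^{r+B+2-L}\|g\|_1^2)=O(H^{-1}\|g\|_1^2)$.

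We split the remaining sum into $O(\log H)$ parts $\Sigma_Q$ in which $Q/2<q\le Q$, where $1\le Q\le H$. Fix a smooth $\chi_1$ supported in $[-2,2]^r$ and equal to $1$ on $[-1,1]^r$. For $y\in\operatorname{supp}\nu$, define $g_y$ by
$$
\widehat{g_y}(z)=\chi\bigl(H(D^{-1}z-y)\bigr)\widehat g(z),
$$
and let $\Pi_y$ be the convolution operator on $\T^r$ with multiplier
$$
\chi_1\bigl(H(D^{-1}z-y)\bigr)\,\mathbf 1[z\notin\cZ]\sum_{Q/2<q\le Q}m_q(z).
$$
Then
\begin{equation}\label{eq:SigmaQ}
\Sigma_Q=H^rN^{-K}\int\langle\Pi_yg_y,g_y\rangle\,d\nu(y).
\end{equation}

By Lemma~\ref{lem:except} we have $\|\Pi_y\|_{2\to2}\ll Q^BH^\eps$. To bound the kernel of $\Pi_y$, we first omit the condition $z\notin\cZ$. By Poisson summation and~\eqref{eq:TQ}, the resulting kernel is
$$
\ll N^KH^{-r}Q^{-A+\eps}\sum_{\substack{\xi\in\Q^r\\ q(\xi)\le H^C}}\bigl|\widehat{\chi_1}(D(\xi-\alpha)/H)\bigr|\ll N^KH^{-r}Q^{-A+\eps},
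$$
because the points $D\xi/H$ are $1$-separated. Restoring the condition changes the kernel by $O(H^{B+2}\#\cZ)=O(N^KH^{-r-A})$. Thus $\|\Pi_y\|_{1\to\infty}\ll N^KH^{-r+\eps}Q^{-A}$. As $\rho>2+2B/A$, the Riesz--Thorin theorem gives
\begin{equation}\label{eq:RT}
\|\Pi_y\|_{\rho'\to\rho}\ll H^\eps(N^KH^{-r})^{1-2/\rho}.
\end{equation}

Next, Fourier inversion shows that
$$
g_y(\alpha)=H^{-r}\int_{\R^r}g(\alpha-D^{-1}\beta)\,\widehat\chi(-\beta/H)\,\e(\beta\cdot y)\,d\beta.
$$
For each $\alpha$, Lemma~\ref{lem:real} therefore gives
$$
\left(\int|g_y(\alpha)|^2d\nu(y)\right)^{\rho'/2}\ll H^{-r\rho'}\int_{\R^r}\bigl|g(\alpha-D^{-1}\beta)\widehat\chi(-\beta/H)\bigr|^{\rho'}d\beta.
$$
We integrate over $\alpha$ and use Minkowski's inequality, noting that $\rho'\le2$. This yields
\begin{equation}\label{eq:gy}
\int\|g_y\|_{\rho'}^2\,d\nu(y)\ll H^{-2r/\rho}\|g\|_{\rho'}^2.
\end{equation}
Substituting~\eqref{eq:RT} and~\eqref{eq:gy} in~\eqref{eq:SigmaQ}, we obtain $\Sigma_Q\ll H^\eps N^{-2K/\rho}\|g\|_{\rho'}^2$, as required.
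\end{proof}

\begin{lemma}\label{lem:level}
In cases {\rm(C)}, {\rm(P)} and {\rm(S)}, for $N^{-c^2/4}\le\eta\le1$ we have
$$
\lambda(\cE(\eta))\ll N^{-K}\eta^{-\rho_0-\eps}.
$$
\end{lemma}

\begin{proof}
Fix $\rho>\rho_0$. We apply~\eqref{eq:TT} and Lemma~\ref{lem:form} with $\cE=\cE(\eta)$ and $H=(C_1\eta^{-2})^{1/c}$, where $C_1$ is large in terms of the implied constant in that lemma. For large $N$ we have $H\le N^c$. The term with $\|g_\cE\|_1^2$ is then at most $\eta^2\lambda(\cE)^2/2$, so
$$
\eta^2\lambda(\cE)^2\ll H^\eps N^{-2K/\rho}\lambda(\cE)^{2-2/\rho}.
$$
Hence $\lambda(\cE)\ll N^{-K}\eta^{-\rho-\eps}$. Since $\rho>\rho_0$ is arbitrary, the result follows.
\end{proof}

\subsection{Arbitrary polynomial families}
We now return to the general polynomial case, and assume that~\eqref{eq:loss} holds for a fixed $\rho\ge2$. We write $\cQ_N$ for $\cQ$ to show the length of the sum. By duality, our assumption means that for every positive integer $M$,
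\begin{equation}\label{eq:dual}
\cQ_M(g)\ll M^{-2K/\rho+\eps}\|g\|_{\rho'}^2.
\end{equation}
Consider the balls
$$
\mathfrak B_N(\alpha_0,H)=\{\alpha\in\T^r:~h(\alpha-\alpha_0)\le H\}.
$$
On such a ball, the loss in~\eqref{eq:dual} depends only on the radius.

\begin{lemma}\label{lem:transfer}
If $H\ge2$ and $g$ is supported in $\mathfrak B_N(\alpha_0,H)$, then
$$
\cQ_N(g)\ll H^\eps N^{-2K/\rho}\|g\|_{\rho'}^2.
$$
\end{lemma}

\begin{proof}
Since $\cQ_N$ is invariant under translations, we may take $\alpha_0=0$. Let $M=\lceil(2H)^{r+3}\rceil$. If $N\le M$, the claim follows from~\eqref{eq:dual}, so suppose that $N>M$.

The ball $\mathfrak B_N(0,H)$ consists of the points $\xi+D_N^{-1}\beta$ with $\xi\in(\Q/\Z)^r$ and $q(\xi)(1+|\beta|)\le H$. Distinct such $\xi$ are at least $H^{-2}$ apart, so this representation is unique. The same is true with $M$ in place of $N$. Hence we can define $\widetilde g$, supported in $\mathfrak B_M(0,H)$, by
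$$
\widetilde g(\xi+D_M^{-1}\beta)=g(\xi+D_N^{-1}\beta).
$$
Then $M^K\|\widetilde g\|_{\rho'}^{\rho'}=N^K\|g\|_{\rho'}^{\rho'}$.

For two such pairs $(\xi,\beta)$ and $(\xi',\beta')$, Lemma~\ref{lem:approx}(ii) shows that the kernels of both $\cQ_N$ and $\cQ_M$ equal
$$
\fs(\xi-\xi')I(\beta-\beta')+O(H^2/M).
$$
Therefore
$$
\cQ_N(g)=(M/N)^{2K}\cQ_M(\widetilde g)+O(H^2M^{-1}\|g\|_1^2).
$$
By~\eqref{eq:dual}, the first term is $O(M^\eps N^{-2K/\rho}\|g\|_{\rho'}^2)$. Furthermore,
$$
\lambda(\mathfrak B_N(0,H))\le N^{-K}\sum_{q\le H}q^r(2H/q)^r\ll H^{r+1}N^{-K}.
$$
So H\"older's inequality gives $\|g\|_1^2\ll H^{r+1}N^{-2K/\rho}\|g\|_{\rho'}^2$, and the second term is also admissible.
\end{proof}

\begin{lemma}\label{lem:level2}
For all $0<\eta\le1$ we have $\lambda(\cE(\eta))\ll N^{-K}\eta^{-\rho-\eps}$.
\end{lemma}

\begin{proof}
If $\eta\le N^{-\delta/3}$, this follows from~\eqref{eq:loss} and Chebyshev's inequality. Otherwise, by Lemma~\ref{lem:approx}(i), we can choose $H$ with $2\le H\ll\eta^{-2/\delta}$ such that
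\begin{equation}\label{eq:far}
|\kappa(\alpha)|\le\eta^2/2\qquad\text{whenever }h(\alpha)>H.
\end{equation}
We may assume that $\lambda(\cE(\eta))>0$. Fix a large integer $J$ and put $Y=(2\eta^{-2})^{1/J}$.

Let $\cE\subseteq\cE(\eta)$ have positive measure. By~\eqref{eq:TT} and~\eqref{eq:far}, there is $\alpha_0$ with
$$
\lambda(\cE\cap\mathfrak B_N(\alpha_0,H))\ge\eta^2\lambda(\cE)/2.
$$
Hence for some $j\in\{1,\ldots,J\}$ we have
$$
\lambda(\cE\cap\mathfrak B_N(\alpha_0,H^{j+1}))\le Y\lambda(\cE\cap\mathfrak B_N(\alpha_0,H^j)).
$$
We call $\cE\cap\mathfrak B_N(\alpha_0,H^j)$ a \emph{cluster}, and we delete the larger ball $\mathfrak B_N(\alpha_0,H^{j+1})$ from $\cE$.

Starting from $\cE=\cE(\eta)$, we repeat this step until at least half of $\cE(\eta)$ has been deleted. Each step deletes measure at least $\eta^2\lambda(\cE(\eta))/4$, so the process stops. Let $\cE_*$ be the union of the clusters $\cE_1,\ldots,\cE_s$ obtained. Then
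\begin{equation}\label{eq:cover}
\lambda(\cE(\eta))\le2Y\lambda(\cE_*).
\end{equation}
By~\eqref{eq:height}, points $\alpha$ and $\alpha'$ in different clusters satisfy $h(\alpha-\alpha')>H$. Using~\eqref{eq:TT}, \eqref{eq:far} and Lemma~\ref{lem:transfer}, we derive
$$
\frac{\eta^2}2\lambda(\cE_*)^2\le\sum_{i=1}^s\cQ_N(g_{\cE_i})\ll H^{J\eps}N^{-2K/\rho}\sum_{i=1}^s\lambda(\cE_i)^{2/\rho'}.
$$
As $2/\rho'\ge1$, the last sum is at most $\lambda(\cE_*)^{2/\rho'}$. Together with~\eqref{eq:cover}, this gives
$$
\lambda(\cE(\eta))\ll N^{-K}\eta^{-\rho-2/J-J\rho\eps/\delta}.
$$
It remains to take $J$ large and then $\eps$ small.
\end{proof}

\section{Proofs of main results}

\subsection{Preliminaries}
We pass from level sets to integrals in the usual way.

\begin{lemma}\label{lem:int}
Let $0<\eta_0\le1$ and $0<\sigma<\rho$. Suppose that $\lambda(\cE(\eta))\ll N^{-K}\eta^{-\sigma}$ for $\eta_0\le\eta\le1$. Then, with an implied constant which may depend on $\sigma$ but not on $\eta_0$,
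$$
\int_{\cE(\eta_0)}|F(\alpha)|^\rho d\alpha\ll N^{-K}.
$$
\end{lemma}

\begin{proof}
Since $|F|\le1$, the integral is at most the sum of $(2\eta)^\rho\lambda(\cE(\eta))$ over $\eta=2^i\eta_0\le1$, $i\ge0$. The terms are $O(N^{-K}\eta^{\rho-\sigma})$, and we sum a geometric progression.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weak}}
Recall that $S=N^{n/2}F$. In cases (C) and (P) we have $\rho_0=2K/n$, and Lemmas~\ref{lem:level} and~\ref{lem:int} give~\eqref{eq:trunc} with $\theta=c^2/4$.

There remain the curves with $K\le2$, which consist of one polynomial $\varphi$. If $K=1$, then~\eqref{eq:loss} holds for $\rho=2$ by Parseval's identity. If $K=2$, then completing the squares shows that any equation $\varphi(x)+\varphi(y)=z$ has $O(N^\eps)$ solutions with $1\le x,y\le N$. By Cauchy's inequality, \eqref{eq:loss} then holds for $\rho=4$. In both cases Lemmas~\ref{lem:level2} and~\ref{lem:int} give~\eqref{eq:trunc} for all $\rho>2K$.

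\subsection{Proof of Theorem~\ref{thm:removal}}
By Lemma~\ref{lem:level2}, applied at the exponent $\rho_1$, the hypothesis of Lemma~\ref{lem:int} holds with $\sigma=(\rho_1+\rho)/2$ for every $\eta_0$. Letting $\eta_0\to0$, we obtain $\int_{\T^r}|F|^\rho\ll N^{-K}$, which is~\eqref{eq:sharp}.

\subsection{Proof of Theorem~\ref{thm:sphere}}
Here $\psi=\sqrt{\#\cX}\,F$ and $N^{d-2}\ll\#\cX\ll N^{d-2}$. Put $\eta_0=N^{-c^2/4}$. By Lemmas~\ref{lem:level} and~\ref{lem:int}, for $\rho>2d/(d-2)$ we have
\begin{equation}\label{eq:top}
\int_{\cE(\eta_0)}|F(\alpha)|^\rho d\alpha\ll N^{-d}.
\end{equation}
This gives the first claim with $\theta=c^2/5$.

The hypothesis of the second claim says that $\int_{\T^d}|F|^{\rho_1}\ll N^{-d+\eps}$. For $\rho>\rho_1$ and small $\eps$ it implies
$$
\int_{\T^d\setminus\cE(\eta_0)}|F(\alpha)|^\rho d\alpha\ll\eta_0^{\rho-\rho_1}N^{-d+\eps}\ll N^{-d}.
$$
Adding~\eqref{eq:top}, we obtain~\eqref{eq:sphere}. Finally, by~\cite[Theorem~2.7]{BD} we may take $\rho_1=2(d-1)/(d-3)$.

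\section{Comments}

Our results do not enlarge the range in which the estimates with a factor $N^\eps$ are known. They show that, for curves and spheres, the whole supercritical range without loss would follow from such an estimate at the critical exponent. We have not tried to optimise $\theta$, and in the cases treated in~\cite{HH1} that paper gives a better value.

Theorem~\ref{thm:sphere} also applies to spectral projectors. Let $d\ge5$, $\rho>2(d-1)/(d-3)$ and $N^{-1}\le\gamma\le1$. Suppose that the frequencies of $f$ lie within distance $\gamma$ of the sphere of radius $N$. They then lie on $O(N\gamma)$ lattice spheres, and Cauchy's inequality gives
$$
\|f\|_\rho\ll N^{(d-1)/2-d/\rho}\gamma^{1/2}\|f\|_2.
$$
In~\cite{Pez} this is obtained for $\rho>2d/(d-4)$.

\begin{thebibliography}{99}

\bibitem{Awe} B. Awerbuch, `Complexity of network synchronization', {\it J. ACM} {\bf 32} (1985), 804--823.

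\bibitem{BCS} R. C. Baker, C. Chen and I. E. Shparlinski, `Bounds on the norms of maximal operators on Weyl sums', arXiv preprint, 2021.

\bibitem{Bo1} J. Bourgain, `On $\Lambda(p)$-subsets of squares', {\it Israel J. Math.} {\bf 67} (1989), 291--311.

\bibitem{Bo2} J. Bourgain, `Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I', {\it Geom. Funct. Anal.} {\bf 3} (1993), 107--156.

\bibitem{Bo3} J. Bourgain, `Eigenfunction bounds for the Laplacian on the $n$-torus', {\it Int. Math. Res. Not.} (1993), 61--66.

\bibitem{BD} J. Bourgain and C. Demeter, `The proof of the $l^2$ decoupling conjecture', {\it Ann. of Math.} {\bf 182} (2015), 351--389.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, `Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three', {\it Ann. of Math.} {\bf 184} (2016), 633--682.

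\bibitem{CDH} J.-C. Cuenin, J. Denson and J. Hickman, `Remarks on space curve $L^2$ Fourier restriction', arXiv:2610.27968.

\bibitem{Dr} S. W. Drury, `Restrictions of Fourier transforms to curves', {\it Ann. Inst. Fourier} {\bf 35} (1985), 117--123.

\bibitem{GT} B. Green and T. Tao, `The quantitative behaviour of polynomial orbits on nilmanifolds', {\it Ann. of Math.} {\bf 175} (2012), 465--540; erratum, {\bf 179} (2014), 1175--1183.

\bibitem{Gr} A. Greenleaf, `Principal curvature and harmonic analysis', {\it Indiana Univ. Math. J.} {\bf 30} (1981), 519--537.

\bibitem{Hen} K. Henriot, `Additive equations in dense variables via truncated restriction estimates', {\it Proc. London Math. Soc.} {\bf 114} (2017); arXiv:1508.05923.

\bibitem{HH1} K. Henriot and K. Hughes, `Discrete restriction estimates of epsilon-removal type for $k$th-powers and $k$-paraboloids', arXiv:1610.03984.

\bibitem{HH2} K. Henriot and K. Hughes, `On restriction estimates for discrete quadratic surfaces', arXiv:1611.00720.

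\bibitem{HW} J. Hickman and J. Wright, `The Fourier restriction and Kakeya problems over rings of integers modulo $N$', arXiv:1801.03176.

\bibitem{KV} R. Killip and M. Vi\c san, `Scale invariant Strichartz estimates on tori and applications', {\it Math. Res. Lett.} {\bf 23} (2016), 445--472.

\bibitem{MSW} A. Magyar, E. M. Stein and S. Wainger, `Discrete analogues in harmonic analysis: spherical averages', {\it Ann. of Math.} {\bf 155} (2002), 189--208.

\bibitem{Pez} D. Pezzi, `Sharp eigenfunction bounds on the torus for large $p$', arXiv:2603.10927.

\bibitem{St} S. B. Stechkin, `An estimate of a complete rational trigonometric sum', {\it Trudy Mat. Inst. Steklov.} {\bf 143} (1977), 188--207.

\bibitem{Tao} T. Tao, `The Bochner--Riesz conjecture implies the restriction conjecture', {\it Duke Math. J.} {\bf 96} (1999), 363--375.

\bibitem{Wo1} T. D. Wooley, `Discrete Fourier restriction via efficient congruencing', {\it Int. Math. Res. Not.} (2017), 1342--1389.

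\bibitem{Wo2} T. D. Wooley, `Nested efficient congruencing and relatives of Vinogradov's mean value theorem', {\it Proc. London Math. Soc.} {\bf 118} (2019), 942--1016.

\end{thebibliography}

\end{document}
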